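\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\floatname{algorithm}{Procedure}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\operatorname{E}}
\newcommand{\again}[3]{\medskip\noindent{\bf #1~#2.} \textit{#3}\medskip}

\title{Impartial Selection with Logarithmic Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A group of agents must elect one of its members, and no agent may be able to influence her own
chance of winning. Let $\Delta$ be the number of votes of the most popular agent. The \emph{loss} of a
mechanism is $\Delta$ minus the expected number of votes of the winner. Bousquet, Norin and Vetta
obtained a loss of $\eps\Delta$ once $\Delta$ is of order $\eps^{-8}$. Caragiannis, Christodoulou and
Protopapas obtained a loss of $O(n^{2/3}\log^{1/3}n)$ for $n$ agents, and of $O(\sqrt n)$ when each agent has one vote.
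We give an impartial mechanism with loss $O(\log\Delta)$ for any number of agents. If each agent has at most $w$
votes, we obtain loss $O(\log(w+1))$, which is constant for single votes.\\
We also prove that constant loss is impossible in general: every randomized impartial mechanism has worst-case loss
$\Omega(\sqrt{\log\Delta/\log\log\Delta})$. Thus the optimal loss is $(\log \Delta)^{\Theta(1)}$, and the
number of votes needed for $(1-\eps)$-optimality is $\eps^{-1}(\log\eps^{-1})^{\Theta(1)}$.
\end{abstract}

\section{Introduction}

The members of a society wish to give a prize to one of their number. Each member names the colleagues she finds
deserving, but each would also like the prize herself. A mechanism for choosing the winner is \emph{impartial} if
a member's ballot has no effect on her own probability of winning. How many votes must such a mechanism give up?

The problem is due to Holzman and Moulin~\cite{HM13} and to Alon et al.~\cite{AFP11}. The ballots form a directed graph
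on $n$ vertices, and we want a winner whose in-degree is close to the maximum in-degree $\Delta$.
A mechanism is \emph{$\alpha$-optimal} if the expected in-degree of its winner is at least $\alpha\Delta$.
Over all graphs the best ratio is $\frac12$, as shown by Fischer and Klimm~\cite{FK15}.
Bousquet, Norin and Vetta~\cite{BNV14} discovered that the barrier disappears when $\Delta$ is large.
Their slicing mechanism is $(1-\eps)$-optimal as soon as $\Delta$ exceeds a threshold $O(\eps^{-8})$ that does not depend on $n$.

It is then natural to study the \emph{loss}, the difference between $\Delta$ and the expected in-degree of the winner.
With $\eps$ tuned to $\Delta$, the threshold of~\cite{BNV14} corresponds to a loss of $O(\Delta^{7/8})$.
Caragiannis, Christodoulou and Protopapas~\cite{CCP19} achieved loss $O(n^{2/3}\log^{1/3}n)$ in general and $O(\sqrt n)$
when every agent casts one vote. They showed that the second bound is optimal within a class of sampling mechanisms.
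Cembrano et al.~\cite{CFHK22} achieved loss $O(n^{(1+\kappa)/2})$ deterministically for out-degrees $O(n^\kappa)$,
and proved that deterministic mechanisms lose $n-1$ on unrestricted graphs. A loss of $O(\log^2 n)$ is possible on average when the
arcs are drawn independently according to known popularities~\cite{CCP21}.
To our knowledge, all previous worst-case guarantees are polynomial, and no unbounded lower bound was known for
general randomized mechanisms. Our main result is an exponential improvement.

\begin{theorem}\label{thm:main}
There is an impartial mechanism whose loss on every graph of maximum in-degree $\Delta$ is at most $256\ln(4\Delta+4)+7$.
\end{theorem}

The mechanism always elects a winner, and it is given neither $\Delta$ nor an accuracy $\eps$.
The same method does better still when ballots are short.

\begin{theorem}\label{thm:short}
If each agent may cast at most $w$ votes, there is an impartial mechanism with loss at most $128\ln(w+1)+2$.
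\end{theorem}

For single votes this replaces $O(\sqrt n)$ by a constant, which is the optimal order.
One would hope for constant loss on all graphs. We show that this is impossible.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, for all sufficiently large $\Delta$ and all $n\ge 2\Delta$, every impartial mechanism has
loss at least $c\sqrt{\log\Delta/\log\log\Delta}$ on some $n$-vertex graph with maximum in-degree $\Delta$.
\end{theorem}

The proof uses only graphs with out-degrees at most $\Delta$, so the loss in Theorem~\ref{thm:short} must also grow with $w$.
Let $M^*_\eps$ be the least $M$ such that some impartial mechanism is $(1-\eps)$-optimal on all graphs with $\Delta\ge M$.
This is the quantity bounded by $O(\eps^{-8})$ in~\cite{BNV14}.

\begin{corollary}\label{cor:threshold}
As $\eps\to0$,
\[
\Omega\left(\frac1\eps\sqrt{\frac{\log(1/\eps)}{\log\log(1/\eps)}}\right)\ \le\ M^*_\eps\ \le\
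O\left(\frac1\eps\log\frac1\eps\right).
\]
\end{corollary}

We do not determine the exponent of the logarithm, which lies between $\frac12$ and $1$. We do show that our upper bound
is tight, up to a $\log\log$ factor, in the more general model in which we prove it (Theorem~\ref{thm:scoretight}).

Both upper bounds come from one procedure, the \emph{cooling mechanism}. It draws a sequence of candidates from distributions that are
increasingly accurate and increasingly sensitive to the ballots. It stops at a random time, chosen to cancel exactly the influence
of the last two candidates. Several of its ingredients are known. The distributions are truncated versions of the exponential mechanism of
McSherry and Talwar~\cite{MT07}, and arise from a shifted entropy regularizer as in~\cite{BCN14}. The trade-off between accuracy and
sensitivity for such rules is studied in~\cite{EMMZ20}. Checking that an answer is stable before using it recalls the propose-test-release method
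of Dwork and Lei~\cite{DL09}. A default winner whose ballot is ignored appears in~\cite{HM13}, and two candidates are compared without their
own ballots in~\cite{FK15,CCP21}. The new point is to use each candidate as a default for the next, in a way that keeps impartiality exact and
makes the costs telescope.

\section{The Model}\label{sec:model}

An election is a directed graph $G=(V,A)$ with no loops or parallel arcs. An arc $uv$ is a vote of $u$ for $v$, and the \emph{ballot}
of $u$ is the set of arcs leaving $u$. We write $d^-(v)$ for the in-degree of $v$ and $\Delta$ for the largest in-degree.
A \emph{mechanism} assigns to each graph $G$ a probability distribution $(p_v(G))_{v\in V}$. It is \emph{impartial} if $p_v(G)=p_v(G')$
whenever $G$ and $G'$ differ only in the ballot of $v$. Its \emph{loss} on $G$ is
\[
\Delta-\sum_{v\in V}p_v(G)\,d^-(v).
\]
We write $[k]=\{1,\dots,k\}$ and $(t)_+=\max(t,0)$.

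We will also need a more abstract setting. In a \emph{scored election}, each of finitely many agents chooses a ballot from a set that includes a
\emph{blank} ballot. The ballots determine a score $D_a\in[0,\Lambda]$ for each agent $a$, where $\Lambda\ge1$ is known.
The election has \emph{width} $w\ge1$ if the following hold for every profile of ballots.
\begin{itemize}
\item[(S1)] The score $D_a$ does not depend on the ballot of $a$.
\item[(S2)] Replacing one ballot by the blank ballot changes at most $w$ scores. Each of these decreases, by at most $1$.
\end{itemize}
Impartiality and loss are defined as before, with scores in place of in-degrees. For a set $S$ of agents, $D_a^S$ is the score of $a$
after all the ballots of $S$ have been replaced by blanks.

\section{The Cooling Mechanism}\label{sec:cool}

This section proves the following theorem and derives Theorems~\ref{thm:main} and~\ref{thm:short} from it.

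\begin{theorem}\label{thm:score}
In a scored election of width $w$, the cooling mechanism is impartial and has loss at most $128\ln(w+1)+2$.
\end{theorem}

Put $k=\lceil\log_2(2\Lambda)\rceil$ and $\beta_j=2^{j-k-6}$ for $-1\le j\le k$. For $j\in[k]$ and a set $S$ of agents, let
\[
f_j(S,\tau)=w+\sum_a\left(e^{\beta_j(D_a^S-\tau)}-1\right)_+ .
\]
As $\tau$ increases, this function falls continuously from $\infty$ to $w$, and it is strictly decreasing while it exceeds $w$.
So, if $\beta_j|S|<\ln2$, there is a unique $\tau_j(S)$ with $f_j(S,\tau_j(S))=2we^{-\beta_j|S|}$. Define
\[
q_j(a,S)=\frac1w\left(e^{\beta_j(D_a^S-\tau_j(S))}-1\right)_+ .
\]
Then $\sum_aq_j(a,S)=2e^{-\beta_j|S|}-1$. In particular, $q_j(\cdot,\emptyset)$ is a probability distribution.
We will see that $q_j(a,S)$ is a lower estimate of $q_j(a,\emptyset)$ that can be computed without opening the ballots of $S$.

The mechanism is given in Procedure~\ref{alg:cool}. There, for $1\le j\le i\le k$, we use the sets
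\[
S_{j,i}=\{s_{j-2},s_{j-1},\dots,s_i\}.
\]
Every $S\subseteq S_{j,i}$ has $\beta_j(|S|+1)\le(k-j+4)2^{j-k-6}\le\frac1{16}$, so all the quantities below are defined.

\begin{algorithm}[t]
\caption{The Cooling Mechanism}
\label{alg:cool}
\begin{algorithmic}
\STATE {\bf SAMPLING PHASE}
\STATE Let $s_{-1}=s_0$ be an agent fixed in advance.
\FOR{$j=1$ to $k$}
\STATE Draw $s_j$ from $q_j(\cdot,\emptyset)$, independently of the other draws.
\ENDFOR
\STATE \
\STATE {\bf ELECTION PHASE}
\STATE $\rho_0\gets1$;\quad $\rho_{k+1}\gets0$
\FOR{$i=1$ to $k$}
\STATE $\rho_i\gets\prod_{j=1}^i q_j(s_j,S_{j,i})/q_j(s_j,\emptyset)$
\ENDFOR
\STATE Draw $I\in\{0,\dots,k\}$, taking the value $i$ with probability $\rho_i-\rho_{i+1}$.
\STATE $S\gets\{s_{I-1},s_I\}$
\STATE {\bf output} the agent $a\in S$ with the larger score $D_a^S$, breaking ties in favor of $s_I$.
\end{algorithmic}
\end{algorithm}

The sampling phase reads all the ballots, so it is not impartial by itself. The election phase repairs this.
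It moves along the sequence, and it passes to a new candidate with just the probability that can be justified without her ballot.
An early draw must withstand the ballots of many later candidates. This is affordable because its sensitivity $\beta_j$ is exponentially smaller than theirs.

\subsection{Analysis of the Sampling Phase}

We first show that little probability is lost by leaving a few ballots unopened.

\begin{lemma}\label{lem:stable}
Let $j\in[k]$ and $\beta_j(|S|+1)<\ln2$. Then
\begin{itemize}
\item[(i)] $q_j(a,S)$ does not depend on the ballots of $S$;
\item[(ii)] $q_j(a,S\cup\{b\})\le q_j(a,S)$ for all agents $a$ and $b$;
\item[(iii)] $\sum_aq_j(a,S\cup\{a\})\ge1-2\beta_j(|S|+1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) holds by definition. We drop the index $j$. Take $b\notin S$, and let $B$ be the set of agents $a$ with
$D_a^{S\cup\{b\}}\ne D_a^S$. By (S2), $|B|\le w$. Write
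\[
f(S,\tau)=(w-|B|)+\sum_{a\in B}\max\left(e^{\beta(D_a^S-\tau)},1\right)+\sum_{a\notin B}\left(e^{\beta(D_a^S-\tau)}-1\right)_+ .
\]
All the terms are non-negative. Adding $b$ to $S$ multiplies each of them by a factor in $[e^{-\beta},1]$. Hence
\[
e^{-\beta}f(S,\tau)\ \le\ f(S\cup\{b\},\tau)\ \le\ f(S,\tau).
\]
Let $\tau^*$ satisfy $f(S,\tau^*)=2we^{-\beta(|S|+1)}$. The two inequalities give
\begin{equation}\label{eq:tau}
\tau(S)\ \le\ \tau(S\cup\{b\})\ \le\ \tau^*,
\end{equation}
and (\ref{eq:tau}) also holds for $b\in S$. Part (ii) follows, since $D_a^{S\cup\{b\}}\le D_a^S$.
By (S1) we have $D_a^{S\cup\{a\}}=D_a^S$. So (\ref{eq:tau}) also gives
\[
\sum_aq(a,S\cup\{a\})\ \ge\ \frac{f(S,\tau^*)-w}{w}\ =\ 2e^{-\beta(|S|+1)}-1\ \ge\ 1-2\beta(|S|+1),
\]
which is (iii). \qed
\end{proof}

Let $\lambda(a)=\max_bD_b-D_a$, and let $\ell_j=\E[\lambda(s_j)]$ for $j\in[k]$.
Stopping near time $j$ will cost about $\beta_j\ell_j$. The next lemma bounds the sum of these costs independently of $k$.

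\begin{lemma}\label{lem:telescope}
We have $\ell_1\ge\dots\ge\ell_k$ and $\sum_{j=1}^k\beta_j\ell_j\le2\ln(w+1)$.
\end{lemma}
\begin{proof}
For a probability distribution $q$ on the agents, and for $\beta>0$, put
\[
R(q)=\sum_a\int_0^{q(a)}\ln(1+wt)\,dt,\qquad
F(\beta)=\min_q\Big(\beta\sum_aq(a)\lambda(a)+R(q)\Big).
\]
The function $R$ is convex and takes values in $[0,\ln(w+1)]$. Concentrating $q$ on an agent of maximum score shows that
$0\le F(\beta)\le\ln(w+1)$.

For $\beta=\beta_j$ and $q=q_j(\cdot,\emptyset)$, the derivative of the objective with respect to $q(a)$ is
\[
\beta_j\lambda(a)+\beta_j\big(D_a-\tau_j(\emptyset)\big)_+\ \ge\ \beta_j\big(\max_bD_b-\tau_j(\emptyset)\big),
\]
with equality when $q(a)>0$. By convexity, $q_j(\cdot,\emptyset)$ attains $F(\beta_j)$.
Using the same distribution at $\beta_{j-1}=\beta_j/2$, we get
\[
\tfrac12\beta_j\ell_j\ \le\ F(\beta_j)-F(\beta_{j-1}).
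\]
Summing over $j$ proves the second assertion. For $j\ge2$, using $q_{j-1}(\cdot,\emptyset)$ at $\beta_j$ gives
$F(\beta_j)-F(\beta_{j-1})\le\frac12\beta_j\ell_{j-1}$, which proves the first. \qed
\end{proof}

\subsection{Analysis of the Election Phase}

By Lemma~\ref{lem:stable}(ii), each factor in $\rho_i$ lies in $[0,1]$ and does not increase with $i$.
Thus $1=\rho_0\ge\rho_1\ge\dots\ge\rho_{k+1}=0$, and $I$ is well defined.

\begin{lemma}\label{lem:impartial}
The cooling mechanism is impartial.
\end{lemma}
\begin{proof}
Fix a sequence of agents $\sigma=(s_1,\dots,s_i)$, where $0\le i\le k$. The probability that the first $i$ draws are $\sigma$ and that $I\ge i$ is
\[
W(\sigma)=\prod_{j=1}^iq_j(s_j,S_{j,i}).
\]
This is also true when some $q_j(s_j,\emptyset)$ is zero, by Lemma~\ref{lem:stable}(ii).
Hence the probability that the first $i$ draws are $\sigma$ and that $I=i$ is
\begin{equation}\label{eq:stop}
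W(\sigma)-\sum_bW(\sigma,b),
\end{equation}
where the sum is omitted if $i=k$. Every set $S_{j,i}$ or $S_{j,i+1}$ occurring in (\ref{eq:stop}) contains both $s_{i-1}$ and $s_i$.
By Lemma~\ref{lem:stable}(i), the value (\ref{eq:stop}) does not depend on their ballots. Neither does the final comparison between them.

The probability that $a$ wins is a sum over the sequences $\sigma$ with $a\in\{s_{i-1},s_i\}$. Each term is (\ref{eq:stop}) times the indicator
that $a$ wins the final comparison, and so is independent of the ballot of $a$. \qed
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:score}.}
It remains to bound the loss. Let $S=\{s_{I-1},s_I\}$. By (S1) and (S2), we have $D_a-1\le D_a^S\le D_a$ for $a\in S$.
So the winner $a$ has $\lambda(a)\le1+\mu_I$, where $\mu_i=\min(\lambda(s_{i-1}),\lambda(s_i))$.
Given the draws, $I=i$ has probability at most $1-\rho_{i+1}$. The loss is therefore at most
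\begin{equation}\label{eq:loss}
1+\ell_k+\sum_{i=0}^{k-1}\E[(1-\rho_{i+1})\mu_i].
\end{equation}
Set $\ell_{-1}=\ell_0=\Lambda$. Then $\ell_j$ is non-increasing, and $\E[\lambda(s_j)]\le\ell_j$ for all $j$.

Fix $i<k$. We have
\[
1-\rho_{i+1}\le\sum_{j=1}^{i+1}X_j,\qquad\text{where}\quad X_j=1-\frac{q_j(s_j,S_{j,i+1})}{q_j(s_j,\emptyset)}\ge0 .
\]
Fix $j$, and condition on all draws other than $s_j$. Then $S_{j,i+1}=S'\cup\{s_j\}$ for a fixed set $S'$ of at most $i-j+3$ agents.
By Lemma~\ref{lem:stable}, the conditional expectation of $X_j$ is
\[
1-\sum_aq_j(a,S'\cup\{a\})\ \le\ 2\beta_j(i-j+4).
\]
Choose $m\in\{i-1,i\}$ with $m\ne j$. Then $\mu_i\le\lambda(s_m)$, and $s_m$ is fixed by the conditioning. Hence
$\E[X_j\mu_i]\le2\beta_j(i-j+4)\ell_{i-1}$. Summing over $j$, with $t=i+1-j$, gives
\[
\E[(1-\rho_{i+1})\mu_i]\ \le\ 2\beta_{i+1}\ell_{i-1}\sum_{t\ge0}\frac{t+3}{2^t}\ =\ 16\beta_{i+1}\ell_{i-1}\ =\ 64\beta_{i-1}\ell_{i-1}.
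\]
Also $\ell_k=64\beta_k\ell_k$. By Lemma~\ref{lem:telescope} and the choice of $k$, the bound (\ref{eq:loss}) is at most
\[
1+64(\beta_{-1}+\beta_0)\Lambda+128\ln(w+1)\ \le\ 2+128\ln(w+1),
\]
as required. \qed

\medskip\noindent\emph{Proof of Theorem~\ref{thm:short}.}
If ballots contain at most $w$ votes, the in-degrees are the scores of an election of width $w$, with $\Lambda=n$. Apply Theorem~\ref{thm:score}. \qed

\subsection{Removing the Dependence on the Number of Agents}

Taking $w=n$ already gives loss $O(\log n)$. To replace $n$ by $\Delta$, we merge the vertices into a small number of teams.

\begin{lemma}\label{lem:teams}
For every positive integer $K$ there is a mechanism $\mathcal M_K$ that is impartial on all graphs and has loss at most
$128\ln(K^2+1)+\frac52$ on graphs with $\Delta<K$.
\end{lemma}
\begin{proof}
Give each vertex one of $K^2$ colors, independently and uniformly. A \emph{team} is a non-empty color class.
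Let $d'(v)$ be the number of teams, other than that of $v$, which contain an in-neighbor of $v$. Clearly $d'(v)\le d^-(v)$.
The score of a team is the largest value of $d'$ among its members. Its \emph{captain} is the first member, in a fixed order of $V$, attaining this value.

Regard each team as an agent whose ballot consists of all the ballots of its members. This ballot affects neither the score nor the
captain of that team. Deleting it lowers each $d'(v)$ by $0$ or $1$. So we have a scored election with $w=\Lambda=K^2$.
The mechanism $\mathcal M_K$ runs the cooling mechanism on it and elects the captain of the winning team. This is impartial for every coloring.

Suppose that $\Delta<K$, and let $v$ have in-degree $\Delta$. The $\Delta+1$ vertices consisting of $v$ and its in-neighbors receive $d'(v)+1$ colors.
Thus $\Delta-d'(v)$ is at most the number of monochromatic pairs among them, whose expectation is $\binom{\Delta+1}2/K^2\le\frac12$.
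The bound now follows from Theorem~\ref{thm:score}. \qed
\end{proof}

It remains to choose $K$ impartially.

\again{Theorem}{\ref{thm:main}}{There is an impartial mechanism whose loss on every graph of maximum in-degree $\Delta$ is at most $256\ln(4\Delta+4)+7$.}

\begin{proof}
Fix a default vertex $u$ and delete its ballot. Call the resulting graph $G'$, and let $\Delta'\ge\Delta-1$ be its maximum in-degree.
Draw $U$ uniformly from $[0,1)$ and put
\[
K(t)=2^{\lceil U+\log_2(t+1)\rceil},\qquad\text{so that}\quad t+1\le K(t)<4(t+1).
\]
Run $\mathcal M_{K(\Delta')}$ on $G'$, and let $v$ be its output. Let $t_v$ be the maximum in-degree of $G'$ after the ballot of $v$ is also deleted.
Elect $v$ if $K(t_v)=K(t_v+1)$, and elect $u$ otherwise.

The ballot of $u$ is never read. Take $v\ne u$ and fix $U$. The number $t_v$ does not depend on the ballot of $v$, and $\Delta'\in\{t_v,t_v+1\}$.
If $K(t_v)\ne K(t_v+1)$, then $v$ never wins. Otherwise $v$ wins with the probability that $\mathcal M_{K(t_v)}$ gives it on $G'$.
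So the mechanism is impartial.

If $\Delta'=0$ the loss is at most $1$, so assume $\Delta'\ge1$. The output is replaced by $u$ only if $K(\Delta'-1)\ne K(\Delta'+1)$.
This has probability at most $\log_2(1+2/\Delta')\le3/\Delta'$. Replacement therefore lowers the expected in-degree in $G'$ by at most $3$.
By Lemma~\ref{lem:teams}, the total loss is at most $1+3+\frac52+128\ln(16(\Delta+1)^2)$. \qed
\end{proof}

For scored elections, the logarithm in Theorem~\ref{thm:score} is essentially necessary.

\begin{theorem}\label{thm:scoretight}
For infinitely many $w$ there is a scored election of width $w$ in which every impartial mechanism has worst-case loss $\Omega(\log w/\log\log w)$.
\end{theorem}

The proof is in the Appendix. Its scores are not sums of votes, so graphs need a separate construction.

\section{The Lower Bound}\label{sec:lower}

\again{Theorem}{\ref{thm:lower}}{There is a constant $c>0$ such that, for all sufficiently large $\Delta$ and all $n\ge 2\Delta$, every impartial mechanism has
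loss at least $c\sqrt{\log\Delta/\log\log\Delta}$ on some $n$-vertex graph with maximum in-degree $\Delta$.}

The idea is visible in the complete directed graph. If one vertex abstains, it becomes the unique leader. Each of these $n$ possible leaders can return to the
\emph{same} complete graph by changing her own ballot, so on average a leader wins with probability $1/n$. This forces a loss of almost $1$.

To force a loss of almost $h$, we give such a move to every vertex that is less than $h$ votes from the top. A vertex then needs moves in many different graphs.
Since she can vote for another vertex only once, we will make these moves use disjoint sets of votes. Arranging this is the main difficulty.

\subsection{Paths and Heights}

Fix an integer $h\ge2$ and a prime $p$ with $h^7\le p\le2h^7$. A \emph{label} is an element of $[h]\times[h^2]\times[h^3]$.
Its first coordinate is its \emph{rank} and its second is its \emph{offset}. We will use a set $P$ of \emph{points} and, for each of the $h^6$ labels, a partition of $P$
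into \emph{blocks} carrying that label.

A \emph{path} of length $m\ge0$ is a sequence $x_0,B_1,x_1,\dots,B_m,x_m$ in which $x_{l-1}$ and $x_l$ are distinct points of the block $B_l$,
and consecutive blocks have different labels. \emph{Step $l$} of the path has the rank and offset of $B_l$.

\begin{lemma}\label{lem:girth}
There is such a system in which $|P|=p^{16h^2}$, every block has $p$ points, and there is at most one path of length at most $2h^2$ from any point to any point.
\end{lemma}

The proof is in the Appendix. We single out two kinds of step along a path. For both, the status of step $l$ depends only on the labels of steps $1,\dots,l$.
\begin{itemize}
\item \emph{Marked steps.} Suppose that $j$ steps before step $l$ are marked, the last being step $l_0$ (with $l_0=0$ if $j=0$).
Step $l$ is \emph{marked} if it has rank $j+1$ and offset $l-l_0$.
\item \emph{Drops.} A step $l$ of rank $j$ and offset $r$ \emph{points to} step $l+r$, provided that this step exists and has rank $j-1$.
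The \emph{chain} of a step consists of that step and all steps reached from it by following pointers.
A step is a \emph{drop} if it is not on the chain of an earlier drop.
\end{itemize}

\begin{lemma}\label{lem:count}
A path with $t$ drops has at most $ht$ steps, and at most $t$ of them are marked.
\end{lemma}
\begin{proof}
The chains of the $t$ drops cover all the steps. Ranks strictly decrease along a chain, so a chain has at most $h$ steps.
Ranks strictly increase along the marked steps, so a chain has at most one marked step. \qed
\end{proof}

Call a path \emph{short} if it has fewer than $h$ drops. A short path has length at most $h(h-1)$, so it is determined by its ends.
Define the \emph{height of $z$ at $x$} by
\[
H_x(z)=\begin{cases}h-t&\text{if there is a short path from $z$ to $x$, and it has $t$ drops,}\\
0&\text{if there is no short path from $z$ to $x$.}\end{cases}
\]
In particular $H_x(x)=h$. For a block $B$ and a point $x\in B$, put
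\[
H_B(z)=\max_{y\in B}H_y(z),\qquad T(x,B)=\{z\in P:H_B(z)>H_x(z)\}.
\]

\begin{lemma}\label{lem:raise}
If $z\in T(x,B)$, then $H_B(z)=H_x(z)+1$. Moreover, there is a path from $z$ to $x$, of length at most $h^2$, whose last step uses $B$ and is a drop.
\end{lemma}
\begin{proof}
Among the points $y\in B$ with $H_y(z)=H_B(z)>0$, choose one whose short path from $z$ has the fewest steps. Then $y\ne x$.
The path does not end with the block $B$, since otherwise its previous point would be a better choice. So we may extend it through $B$ to $x$.
If the new step were not a drop, we would have $H_x(z)=H_y(z)$. Thus it is a drop, and $H_x(z)\ge H_y(z)-1$. \qed
\end{proof}

\subsection{The Options of a Voter}

Suppose that $H_x(v)>0$, and let $\pi$ be the short path from $v$ to $x$. A pair $(x,B)$ with $x\in B$ is an \emph{option of $v$} if $B$ is not the last block of $\pi$,
and extending $\pi$ through $B$ produces a marked step.

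\begin{lemma}\label{lem:options}
For every point $v$:
\begin{itemize}
\item[(i)] if $H_x(v)>0$, then $v$ has at least $h^3-1$ options of the form $(x,B)$;
\item[(ii)] each block occurs in at most one option of $v$;
\item[(iii)] the sets $T(x,B)$, over all options $(x,B)$ of $v$, are pairwise disjoint and do not contain $v$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By Lemma~\ref{lem:count}, the short path from $v$ to $x$ has at most $h-1$ marked steps and at most $h(h-1)$ steps.
So the rank and offset required of a further marked step lie in $[h]$ and $[h^2]$.
Exactly $h^3$ blocks through $x$ have this rank and offset, and at most one of them is excluded.

(ii) Suppose that $(x,B)$ and $(x',B)$ are options with $x\ne x'$. The short path from $v$ to $x$ extends through $B$ to $x'$.
The short path from $v$ to $x'$ does not end with $B$. These two paths contradict Lemma~\ref{lem:girth}.

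(iii) Let $(x,B)$ be an option and let $z\in T(x,B)$. Follow the path of Lemma~\ref{lem:raise} from $z$ to $x$, and then follow the short path from $v$ to $x$ backwards.
The two blocks meeting at $x$ differ. So this is a path $\gamma$ from $z$ to $v$, of length between $1$ and $2h^2$.
By Lemma~\ref{lem:girth}, $z\ne v$, and $\gamma$ is determined by $z$ and $v$.
The option corresponds to a step $l$ of $\gamma$ with $(x_l,B_l)=(x,B)$. This step is a drop of $\gamma$, and it is marked in the reverse of $\gamma$.

Suppose that $z$ lies in the sets of two different options. We obtain two steps $l<l'$ of $\gamma$, both drops, and both marked in the reverse of $\gamma$.
Consider any step that is marked in the reverse of $\gamma$ and has rank $j\ge2$. Its offset is its distance to the next such step in the direction of $v$,
and that step has rank $j-1$. So, in $\gamma$, the first of these steps points to the second.
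It follows that $l'$ is on the chain of $l$. Thus $l'$ is not a drop, a contradiction. \qed
\end{proof}

\subsection{The Hard Elections}

\noindent\emph{Proof of Theorem~\ref{thm:lower}.}
Let $h$ be the largest integer with $(2h^7)^{16h^2}+h\le\Delta$. Then $h=\Omega(\sqrt{\log\Delta/\log\log\Delta})$ and $|P|\le\Delta-h$.
The vertices of our graphs are the points of $P$ and an ordered list of $n-|P|\ge\Delta$ \emph{auxiliary} vertices.

Let $\omega$ consist of an independent uniform bit $\omega(v,x,B)$ for each point $v$ and each option $(x,B)$ of $v$.
For a function $H:P\to\{0,\dots,h\}$, define a graph $G(\omega,H)$ as follows.
\begin{itemize}
\item Each point $v$ votes for the union of the sets $T(x,B)$ with $\omega(v,x,B)=1$.
\item Each point $z$ also receives votes from an initial segment of the auxiliary vertices, chosen so that $z$ has in-degree exactly $\Delta-h+H(z)$.
\end{itemize}
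There are no loops, by Lemma~\ref{lem:options}(iii). The required segment exists because $z$ receives at most $|P|\le\Delta-h$ votes from points.
Auxiliary vertices receive no votes.

Fix an impartial mechanism. For a point $x$ and a block $B$, write
\[
\bar p_v(x)=\E_\omega[p_v(G(\omega,H_x))],\qquad \bar p_v(B)=\E_\omega[p_v(G(\omega,H_B))].
\]
Let $(x,B)$ be an option of $v$ with $\omega(v,x,B)=0$, and obtain $\omega'$ by setting this bit to $1$.
By Lemma~\ref{lem:options}(iii), the change gives exactly one new vote to each point of $T(x,B)$.
By Lemma~\ref{lem:raise}, $H_B-H_x$ is the indicator function of the same set. So $G(\omega,H_x)$ and $G(\omega',H_B)$ have the same auxiliary votes,
and they differ only in the ballot of $v$. By impartiality,
\[
p_v(G(\omega,H_x))=p_v(G(\omega',H_B)).
\]
Since $\omega\mapsto\omega'$ is injective, the outcomes with $\omega(v,x,B)=0$ contribute at most $\bar p_v(B)$ to $\bar p_v(x)$.

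Suppose that $H_x(v)>0$. By Lemma~\ref{lem:options}(i), the probability that all the options of $v$ at $x$ have bit $1$ is at most $2^{1-h^3}$. Hence
\[
\bar p_v(x)\ \le\ 2^{1-h^3}+\sum_{B:\ (x,B)\text{ is an option of }v}\bar p_v(B).
\]
Sum this over all pairs $(v,x)$ with $H_x(v)>0$. By Lemma~\ref{lem:options}(ii), each term $\bar p_v(B)$ occurs at most once.
Also $\sum_v\bar p_v(B)\le1$ for each of the $h^6|P|/p$ blocks. Therefore
\[
\frac1{|P|}\sum_{x\in P}\ \sum_{v:\,H_x(v)>0}\bar p_v(x)\ \le\ |P|\,2^{1-h^3}+\frac{h^6}p\ \le\ \frac2h .
\]
The last inequality holds for large $h$, since $\log|P|=O(h^2\log h)$.

So on some graph $G(\omega,H_x)$, a point of positive height wins with probability at most $2/h$. This graph has maximum in-degree $\Delta$, attained at $x$.
Every vertex other than the points of positive height has in-degree at most $\Delta-h$. The loss is thus at least $h(1-2/h)=h-2$. \qed

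\medskip\noindent\emph{Proof of Corollary~\ref{cor:threshold}.}
The loss in Theorem~\ref{thm:main} is at most $\eps\Delta$ once $\Delta\ge C\eps^{-1}\log\eps^{-1}$, for a suitable constant $C$.
Conversely, apply Theorem~\ref{thm:lower} with $\Delta=\max(M^*_\eps,\lceil1/\eps\rceil)$. For small $\eps$ this gives
$\eps\Delta\ge c\sqrt{\log(1/\eps)/\log\log(1/\eps)}>2$. Hence $\Delta=M^*_\eps$, and the lower bound follows. \qed

\medskip
We close with two remarks. First, the proof of Theorem~\ref{thm:lower} uses only that the winning probabilities sum to at most $1$.
It therefore also covers mechanisms that may elect nobody, as in~\cite{CCP19,CFHK22}.

Second, the exact order of the optimal loss on graphs remains open. By Theorem~\ref{thm:scoretight}, an argument that uses only (S1) and (S2)
cannot improve Theorem~\ref{thm:score} by more than a $\log\log$ factor. A substantially better mechanism would have to exploit further structure,
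such as the fact that in-degrees are sums of votes.

\section*{Appendix}

We give the two deferred proofs. The first follows Margulis's method~\cite{Mar82} of obtaining large girth from matrix groups.

\again{Lemma}{\ref{lem:girth}}{There is a system of points and blocks in which $|P|=p^{16h^2}$, every block has $p$ points, and there is at most one path of
length at most $2h^2$ from any point to any point.}

\begin{proof}
Let $P$ be the group of $2\times2$ matrices over $\mathbb F_p[t]/(t^{4h^2+1})$ that are congruent to the identity $\mathrm{Id}$ modulo $t$.
It has $p^{16h^2}$ elements. Identify the labels with distinct elements of $\mathbb F_p$. For a label $i$, put
\[
N_i=\begin{pmatrix}1\\ i\end{pmatrix}\begin{pmatrix}-i&\ 1\end{pmatrix},\qquad
\Gamma_i=\{\mathrm{Id}+ctN_i:c\in\mathbb F_p\}.
\]
The row factor of $N_i$ times the column factor of $N_{i'}$ is $i'-i$. So $N_i^2=0$, and $N_{i_1}\cdots N_{i_m}\ne0$ whenever consecutive indices differ.
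In particular $\Gamma_i$ is a subgroup of order $p$. The blocks with label $i$ are its left cosets.

A path from $x$ to $y$ expresses $x^{-1}y$ as a reduced word, that is, as a product $\prod_{l=1}^m(\mathrm{Id}+c_ltN_{i_l})$ with all $c_l\ne0$ and consecutive indices distinct.
Two different paths of length at most $2h^2$ would give, after cancellation, a reduced word of length $1\le m\le4h^2$ equal to $\mathrm{Id}$.
But the coefficient of $t^m$ in that word is $c_1\cdots c_mN_{i_1}\cdots N_{i_m}\ne0$. \qed
\end{proof}

The second proof averages over ordered partitions, which also underlie the deterministic lower bound of~\cite{CFHK22}.

\again{Theorem}{\ref{thm:scoretight}}{For infinitely many $w$ there is a scored election of width $w$ in which every impartial mechanism has worst-case loss $\Omega(\log w/\log\log w)$.}

\begin{proof}
Fix $h\ge2$ and take $w=\sum_{j=0}^h(2h)^j$ agents. We force a loss of $h/2$.
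A \emph{layering} is an ordered partition $(L_0,\dots,L_h)$ of the agents with $|L_j|=(2h)^j$.
A \emph{$j$-hub} is an ordered partition obtained from a layering by moving one agent $a$ from $L_j$ to $L_{j+1}$.
Join the layering to this hub by an edge \emph{owned} by $a$. A $j$-hub has $(2h)^{j+1}+1$ edges.
Passing through a hub swaps the owners of the two edges used, who lie in adjacent layers. Hence the resulting bipartite graph is connected.

A ballot of $a$ is either a set of edges owned by $a$ or a separate blank symbol. A profile without blanks is then a set of edges.
Fix a layering $X_0$. For a layering or hub $X$, let $\mathcal P(X)$ be the family of edge sets whose set of odd-degree nodes is $\{X_0\}\triangle\{X\}$.
It is non-empty by connectivity. A profile $y$ is \emph{valid} if $y\in\mathcal P(X)$ for a layering $X$.
In that case, let $j_y(a)$ be the index of the layer of $X$ containing $a$.

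Suppose that two valid profiles $y,y'$ differ in the ballots of exactly the set $S$. Their symmetric difference contains a path between their layerings, and its edges are owned by $S$.
Along this path, agents outside $S$ stay in place. An agent of $S$ moves one layer at a time, and visits only layers initially occupied by $S$. So for every $a$,
\begin{equation}\label{eq:lip}
|j_y(a)-j_{y'}(a)|\le|S\setminus\{a\}|.
\end{equation}
For any profile $y$, define
\[
D_a(y)=\max_{y'\text{ valid}}\Big(h-j_{y'}(a)-|\{b\ne a:y_b\ne y'_b\}|\Big)_+ .
\]
These scores satisfy (S1) and (S2). By (\ref{eq:lip}), $D_a(y)=h-j_y(a)$ when $y$ is valid.

Fix an impartial mechanism, and let $\bar p_a(X)$ be the probability that $a$ wins on a uniformly random profile in $\mathcal P(X)$.
If $a$ owns an edge $XX'$, then toggling this edge is a bijection from $\mathcal P(X)$ to $\mathcal P(X')$ that changes only the ballot of $a$.
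Thus $\bar p_a(X)=\bar p_a(X')$. Each agent outside $L_h$ owns an edge at a given layering, and the edges at a hub have distinct owners.
So the sum of $\bar p_a(X)$, over all layerings $X$ and all $a\notin L_h$, is at most the number of hubs.

Counting edges shows that, for each $j<h$, the number of $j$-hubs is at most $\frac1{2h}$ times the number of layerings.
Hence on some valid profile the winner lies in $L_h$ with probability at least $\frac12$. There the agents of $L_h$ have score $0$, while the maximum score is $h$. \qed
\end{proof}

\end{document}
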